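\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mainthm}{Main Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{quest}{Question}
\newtheorem*{rem}{Remark}

\newcommand{\In}{\mathsf{In}}
\newcommand{\Out}{\mathsf{Out}}
\newcommand{\Lf}{\mathsf{Left}}
\newcommand{\Rt}{\mathsf{Right}}
\newcommand{\ov}{\mathrm{ov}}
\newcommand{\half}{\tfrac12}

\begin{document}

\title[Growth and genericity in Thompson's group $F$]{Growth and genericity of irreducible elements in Thompson's group $F$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the order of growth of Thompson's group $F$ for every finite generating set: the ball of radius $n$ has size comparable to $n^k e^{\omega n}$ with $k\in\{0,1,2\}$. The exponent $k$ governs the generic element. If $k=0$, then elements without fixed points in the open unit interval are exponentially generic, and the commutator subgroup is growth-tight. If $k>0$, then these elements are not generic, and the commutator subgroup has full growth rate.

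Both $k=0$ and $k=1$ occur for word metrics, and $k=2$ occurs when generators may have different lengths. Thus purely exponential growth and genericity are equivalent in $F$, and both depend on the generating set.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1} \tableofcontents

\section{Introduction}

\subsection{Main results on growth and genericity}

In many groups, an element chosen uniformly from a large ball is irreducible, in a sense appropriate to the group. This is known, with an exponentially small proportion of exceptions, for:
\begin{itemize}
\item contracting elements in statistically convex-cocompact actions, by Yang \cite{Yang};
\item pseudo-Anosov elements in every Cayley graph of a mapping class group, by Ding and Yang \cite{DY}, following Choi \cite{Choi1};
\item Morse elements in every Cayley graph of an acylindrically hyperbolic group, again by \cite{DY}, following \cite{Choi2}.
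\end{itemize}
For an arbitrary proper action with a contracting element, Yang \cite{Yang} deduced genericity from purely exponential growth. All these results draw on negative curvature, and in the last two the generating set plays no role.

This paper settles the corresponding problem in a group where those tools are unavailable. Thompson's group $F$ consists of the increasing piecewise linear homeomorphisms of $[0,1]$ with finitely many breakpoints, all dyadic, and with slopes in $2^{\mathbb Z}$. It is finitely presented and of exponential growth, and its proper quotients are abelian \cite{CFP}. It has no non-abelian free subgroup \cite{BS}, so it is not acylindrically hyperbolic. Call an element of $F$ \textit{reducible} if it fixes a point of $(0,1)$, and \textit{irreducible} otherwise.

\begin{quest}
Fix a finite generating set of $F$. Does $F$ have purely exponential growth? Are the irreducible elements generic?
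\end{quest}

The terms are as follows. Let $S=S^{-1}$ be a finite generating set, and give each $s\in S$ a length $\|s\|=\|s^{-1}\|>0$. This defines a \textit{weighted word metric} $|\cdot|$, which is the usual word metric when all lengths are $1$. For $X\subset F$ put
$$
B(n)=\{g\in F: |g|\le n\},\qquad \omega(X)=\limsup_{n\to\infty}\frac{\log\sharp (X\cap B(n))}{n},\qquad \omega=\omega(F).
$$
The growth is \textit{purely exponential} if $\sharp B(n)\asymp e^{\omega n}$. A set $X$ is \textit{growth-tight} if $\omega(X)<\omega$. It is \textit{generic} if its proportion in $B(n)$ tends to $1$, and \textit{exponentially generic} if its complement is growth-tight.

\begin{mainthm}\label{ThmA}
For every weighted word metric on $F$ there is $k\in\{0,1,2\}$ such that
$$\sharp B(n)\asymp n^k e^{\omega n}\qquad (n\ge 1).$$
If $k=0$, then the irreducible elements are exponentially generic. If $k\geq 1$, then the proportion of reducible elements in $B(n)$ is bounded away from zero, and $\omega([F,F])=\omega$.
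\end{mainthm}

Elements of $[F,F]$ are reducible. So in $F$ the implication from growth to genericity becomes an equivalence.

\begin{cor}
For a weighted word metric on $F$ the following are equivalent:
\begin{enumerate}
\item the growth is purely exponential;
\item the irreducible elements are generic;
\item the irreducible elements are exponentially generic;
\item the commutator subgroup is growth-tight.
\end{enumerate}
\end{cor}

The theorem also shows that $\frac1n\log\sharp B(n)=\omega+O(\frac{\log n}{n})$. Since the word problem of $F$ is solvable, this has the following consequence.

\begin{cor}
The growth rate of $F$ with respect to any finite generating set is a computable real number.
\end{cor}

\subsection{Dependence on the generating set}

Every case of Main Theorem \ref{ThmA} occurs. In particular, both parts of the Question have a positive answer for some generating sets and a negative answer for others.

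\begin{mainthm}\label{ThmB}
There is a word metric on $F$ with $k=0$, a word metric with $k=1$, and a weighted word metric with $k=2$.
\end{mainthm}

Such dependence is familiar for a direct product of free groups, where the generating set decides which factor dominates. In $F$ the competition is between kinds of dynamics, as the following outline explains.

\begin{proof}[Sketch of the proof of Main Theorem \ref{ThmA}]
Regard the intervals $[2^{-j-1},2^{-j}]$ as the cells of a stack at $0$, and their mirror images as a stack at $1$. A generator pushes or pops boundedly many cells on each stack and acts affinely on the deeper cells. If a word pushes a cell and pops it later, then a modification of that cell can be inserted at one time and undone at the other. Counting these modifications shows that shortest words rarely do this.

Consequently, along a typical shortest word each stack first shrinks and then grows. The word has three phases: an inward phase where both stacks shrink, a sideways phase where one shrinks and the other grows, and an outward phase where both grow. We prove that each phase accounts for either $\asymp e^{\omega n}$ elements of length at most $n$, or exponentially fewer. The number of phases of the first kind is $k+1$. A dominant sideways phase moves every point in one direction, whereas a dominant inward phase creates a fixed point.
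\end{proof}

\begin{rem}
These results concern the single group $F$ and do not provide a general theory for groups without contracting elements. We do not decide whether $k=2$ occurs for an unweighted word metric, or whether reducible elements are generic when $k=1$. We also do not compute $k$ for the standard generators.
\end{rem}

\subsection{Related works on counting in $F$}

Earlier work on the growth of $F$ concentrates on the standard generators, for which there is an exact length formula. Guba \cite{Guba} proved $e^\omega\ge(3+\sqrt5)/2$ for these generators. Elder, Fusy and Rechnitzer \cite{EFR} obtained the upper bound $2.62167\ldots$ from an enumeration of spheres. For an arbitrary generating set, we know of no published upper bound on $\sharp B(n)$ sharper than $e^{\omega n+o(n)}$.

Random elements and subgroups of Thompson's groups were studied by Cleary, Elder, Rechnitzer and Taback \cite{CERT}, by Golan Polak \cite{Golan}, and by Cleary and Fossas Tenas \cite{CF}. Those papers order elements by the size of their tree diagrams instead of by word length. For arbitrary word metrics, the closest result we know is that of de las Heras, Klopsch and Zozaya \cite{HKZ}: the base group of a wreath product $H\wr\mathbb Z$ has density zero.

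Two ideas in our proof come from the theory of self-avoiding walks. The decomposition in \S\ref{SecDecomp} is a two-coordinate version of the bridge decomposition of Hammersley and Welsh \cite{HW}. The count of sparse insertions in \S\ref{SSExchange} follows the principle of Kesten's pattern theorem \cite{Kesten}; an insertion argument of this kind also drives \cite{DY}. Bounding a Poincar\'e series through injectivity of products, as in Lemma \ref{free}, is a standard device in work on growth tightness, cf.\ \cite{Yang}.

The paper is organized as follows. Section \ref{SecPrelim} introduces four types of words and the exchange operation. Section \ref{SecExamples} constructs the generating sets for Main Theorem \ref{ThmB}. In \S\ref{SecGeneric} we state a precise form of Main Theorem \ref{ThmA} and prove it assuming the estimates of Proposition \ref{key}. That proposition is established in \S\S\ref{SecSlope}, \ref{SecDecomp} and \ref{SecSub}.

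\section{Preliminary}\label{SecPrelim}

\subsection{Notations and conventions}

We write $f\prec g$ if $f\le Cg$ for a constant $C$, which may depend on the metric and on parameters already fixed. We write $f\asymp g$ if $f\prec g\prec f$. Radii are non-negative integers, and the index $i$ always lies in $\{0,1\}$.

The group $F$ acts on the right. A \textit{vertex} is a finite binary string $v$. Its \textit{level} is its number of digits, and $I_v\subset[0,1]$ is the corresponding closed dyadic interval. The string of $j$ digits $i$ is written $i^j$. A vertex is \textit{interior} if it contains both digits.

We say that $g$ \textit{carries} $v$ to $v'$ if it maps $I_v$ affinely onto $I_{v'}$. It then carries $vw$ to $v'w$ for every string $w$. Let $D(g)$ be the set of vertices not carried by $g$. It is finite and closed under ancestors, and it is the set of carets of the domain tree in the reduced diagram of $g$. Let $x\in F$ be the element carrying $0,10,11$ to $00,01,1$.

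We use the following standard facts \cite{CFP}.
\begin{itemize}
\item Two finite partitions of $[0,1]$ by dyadic points, with equally many parts, are matched by an element of $F$. It can be chosen affine on each pair of corresponding parts of the form $I_v,I_{v'}$.
\item At most $16^j$ elements satisfy $\sharp D(g)\le j$, since each is given by a pair of binary trees with $j$ carets.
\item The maps $\chi_i(g)=-\log_2 g'(i)$ are homomorphisms to $\mathbb Z$ with common kernel $[F,F]$. If $g$ carries $i^j$, it carries it to $i^{j+\chi_i(g)}$.
\end{itemize}

Rescale the metric so that all generators have length at least $1$. Fix an integer $K\geq 1$ such that every $s\in S$ satisfies $\|s\|\le K$ and $|\chi_i(s)|\le K$, and carries all vertices of level $K$. A word $W$ over $S$ has length $\|W\|$ and value $\overline W\in F$. We write $\chi_i(W)$ for $\chi_i(\overline W)$, so that $|\chi_i(W)|\le K\|W\|$.

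Cutting words gives $\sharp B(n+m)\prec\sharp B(n)\,\sharp B(m)$. By Fekete's lemma,
\begin{equation}\label{fekete}
e^{\omega n}\prec \sharp B(n)=e^{\omega n+o(n)}.
\end{equation}
Here $\omega>0$, because $F$ has exponential growth.

\subsection{Depths of a word}

The \textit{height} $h_i(p)$ at a position $p$ of a word $W$ is the value of $\chi_i$ on the prefix ending at $p$. The \textit{depths} of $W$ are the five non-negative numbers
$$
\alpha_i(W)=-\min h_i,\qquad \beta_i(W)=\chi_i(W)-\min h_i,\qquad \gamma(W)=\gamma(\overline W),
$$
where
$$
\gamma(g)=\min_{0<y<1}\big(\delta_1(y)+\delta_0(yg)\big),\qquad \delta_0(y)=-\log_2y,\quad \delta_1(y)=-\log_2(1-y).
$$
Thus $\alpha_i$ and $\beta_i$ measure how far the stack at $i$ is popped and pushed. The number $\gamma(g)$ is large when $g$ takes a point close to $1$ to a point close to $0$.

Inverting a word interchanges $\alpha_i$ and $\beta_i$. Conjugating by $y\mapsto 1-y$ interchanges the indices $0$ and $1$, and replaces $S$ by another generating set. The composition of these two symmetries preserves $\gamma$.

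Let $D(W)$ be the union of the sets $D(\overline U)$ over all prefixes $U$ of $W$, and put $R(W)=D(W^{-1})$. The \textit{overlap} of two words is
$$\ov(U,V)=\sharp\big(R(U)\cap D(V)\big).$$

\begin{lem}\label{depth}
The following hold for all words $U,V,W$.
\begin{enumerate}
\item $\overline W$ carries $i^{\alpha_i(W)+K}$ to $i^{\beta_i(W)+K}$.
\item $\gamma(W)\le\min\{\beta_0(W),\alpha_1(W)\}+K+1$.
\item $\ov(U,V)\ge\min\{\beta_i(U),\alpha_i(V)\}$.
\item Every depth $\xi$ satisfies $\xi(U)+\xi(V)\le\xi(UV)+2\,\ov(U,V)+K+2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) As the letters are applied in turn, the level of the vertex never drops below $K$.

(2) Use (1) with $y=2^{-\alpha_0-K}$ and with $y=1-2^{-\alpha_1-K}$.

(3) A prefix of $V$ with $\chi_i=-\alpha_i(V)$ cannot carry $i^j$ for $j<\alpha_i(V)$. So these vertices lie in $D(V)$. Likewise $i^j\in R(U)$ for $j<\beta_i(U)$.

(4) Put $\ell_i=\min\{\beta_i(U),\alpha_i(V)\}$ and $W=UV$. For $\xi=\alpha_i$ or $\beta_i$, the definitions give $\xi(U)+\xi(V)=\xi(W)+\ell_i$.

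For $\gamma$, let $y$ attain the minimum for $\overline W$, and put $y'=y\overline U$. By symmetry assume $y'\le\half$. Then
$$\gamma(U)\le\delta_1(y)+\delta_0(y'),\qquad \gamma(V)\le 1+\delta_0(y\overline W).$$
If $\ell_0=\beta_0(U)$, then $\gamma(U)\le\ell_0+K+1$ by (2), and the claim follows. It also follows if $\delta_0(y')\le\ell_0+K$. In the remaining case $\ell_0=\alpha_0(V)$ and $\delta_0(y')>\ell_0+K$, so (1) gives $\delta_0(y\overline W)=\delta_0(y')+\beta_0(V)-\ell_0$. Applying (2) to $V$, we get
$$\gamma(U)+\gamma(V)\le\delta_1(y)+\delta_0(y')+\beta_0(V)+K+1=\gamma(W)+\ell_0+K+1.$$
This completes the proof.
\end{proof}

The next observation lets us recover the factors of a product.

\begin{lem}\label{recover}
Suppose that $a^{-1}$ carries the vertex $1$ and $b$ carries the vertex $0$. Then $a$ and $b$ are determined by $g=ab$ together with either of the points $(\half)a^{-1}$, $(\half)b$.
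\end{lem}

\begin{proof}
The element $g$ takes the first point to the second, so both are known. The first determines $a^{-1}$ on $[\half,1]$. The second determines $b$, and hence $a^{-1}=bg^{-1}$, on $[0,\half]$.
\end{proof}

\subsection{Types}

Let $J$ be a set of at most three depths. The \textit{$J$-slack} of a word $W$ is $\sum_{\xi\in J}\xi(W)$. Let $N_J(n,t)$ be the set of values of words of length at most $n$ and $J$-slack at most $t$, and put
$$\mu_J(n,t)=e^{-\omega n}\,\sharp N_J(n,t).$$
The words are not required to be shortest. We write $N_J(n,t;\chi_i=r)$ and $\mu_J(n,t;\chi_i=r)$ when only elements with $\chi_i=r$ are counted. Note that $N_\emptyset(n,t)=B(n)$.

\begin{defn}
The four \textit{types} are the sets
$$\In=\{\beta_0,\beta_1\},\quad \Lf=\{\alpha_0,\beta_1\},\quad \Rt=\{\beta_0,\alpha_1\},\quad \Out=\{\alpha_0,\alpha_1\}.$$
A type $J$ is \textit{critical} if $\omega_J=\omega$, where
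$$\omega_J=\sup_{t}\,\limsup_{n\to\infty}\frac{\log\sharp N_J(n,t)}{n}.$$
\end{defn}

By inversion, $\mu_\In=\mu_\Out$ and $\mu_\Lf=\mu_\Rt$.

\subsection{Exchanges}\label{SSExchange}

For an interior vertex $v$, let $\phi_v$ be the rescaled copy of $x$ supported on $I_v$. If $g$ carries $v'$ to $v$, then $g^{-1}\phi_{v'}g=\phi_v$.

\begin{lem}[Exchange]\label{exchange}
There is an integer $L\geq 1$ with the following property. Given words $U,V$ with $\ov(U,V)\ge\ell\ge1$, there are at least $\ell-1$ interior vertices whose intervals have disjoint interiors, such that the following holds. If $\phi$ is the product of $\phi_v$ over any $j$ of them, then $\overline U\phi$ and $\phi^{-1}\overline V$ are the values of words $U',V'$ satisfying
$$\|U'\|\le\|U\|+Lj,\qquad \chi_i(U')=\chi_i(U),\qquad \xi(U')\le\xi(U)+L$$
for every depth $\xi$, and likewise for $V'$ and $V$.
\end{lem}

We call the passage from $(U,V)$ to $(U',V')$ an \textit{exchange of size $j$}. It does not change the value of the product.

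\begin{proof}
Fix words for the finitely many elements $\phi_{v'}^{\pm1}$ with $v'$ interior of level at most $K$. Let $L$ bound their lengths and the absolute values of their heights.

The set $O=R(U)\cap D(V)$ is closed under ancestors. It has $\sharp O+1$ children outside $O$, and their intervals partition $[0,1]$. All but two of these children are interior, and these are the vertices we use.

Let $v$ be one of them, with parent $u$. Let $sQ$, with $s\in S$, be the shortest suffix of $U$ whose inverse does not carry $u$. Then $\overline Q{}^{-1}$ carries $u$ to a vertex not carried by $s^{-1}$, which therefore has level less than $K$. So $\overline Q$ carries some interior $v'$ of level at most $K$ to $v$. Multiplying by $\phi_v$ on the right thus amounts to inserting the word for $\phi_{v'}$ in front of $Q$. The elements $\phi_v$ commute, so several insertions can be made, beginning with the longest suffix. This gives $U'$, and $V'$ is obtained in the same way.

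The inserted words have $\chi_i=0$, so the minimum of $h_i$ drops by at most $L$. This bounds $\alpha_i$ and $\beta_i$. Finally, $\delta_0$ and $\delta_1$ vary by at most $1$ on the interval of an interior vertex, so $\gamma$ increases by at most $1$.
\end{proof}

Fix $\theta>0$ with $\theta L\le 1$ and $2\theta\le e^{-2\omega L-1}$. Put
$$\sigma(\ell)=L\lfloor\theta\ell\rfloor\le\ell .$$
An exchange of size $\lfloor\theta\ell\rfloor$ increases each of the two lengths by at most $\sigma(\ell)$, and each slack by at most $3L$.

\begin{lem}[Cost of an overlap]\label{cost}
Let $X\subset F$, and for each $g\in X$ choose a word $W_1\cdots W_q$ with value $g$. Fix a set of cuts between consecutive factors, such that no factor is adjacent to two of them. Suppose that, for every $g$, the two factors at the cut $c$ have overlap at least $\ell_c\geq 0$.

Let $Y_1,\dots,Y_q\subset F$ contain all values that the respective factors can take after an exchange of size $\lfloor\theta\ell_c\rfloor$ at each of these cuts. Then
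$$\sharp X\le\prod_c e^{1-\theta\ell_c-2\omega\sigma(\ell_c)}\cdot\prod_{l=1}^q\sharp Y_l .$$
\end{lem}

\begin{proof}
The new values determine their product $g$, and hence the chosen word. They then determine $\phi$ at each cut, and so the vertices used there. It therefore suffices to show that a cut with $\ell_c=\ell$ admits at least $e^{\theta\ell-1+2\omega\sigma(\ell)}$ exchanges of size $j=\lfloor\theta\ell\rfloor$. This is clear for $j=0$. For $j\ge1$ we have $\binom{\ell-1}{j}\ge(2\theta)^{-j}\ge e^{j+2\omega Lj}$.
\end{proof}

In applications the factor $e^{-2\omega\sigma(\ell)}$ compensates for the two longer words, and $e^{-\theta\ell}$ is a net gain.

\section{Generating sets with a non-critical type}\label{SecExamples}

The following proposition is the constructive part of Main Theorem \ref{ThmB}.

\begin{prop}\label{examples}
For each $J\in\{\In,\Lf\}$ there is a word metric on $F$ in which $J$ is not critical.
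\end{prop}

\begin{proof}
If $J=\In$, let $\tau=x$. If $J=\Lf$, let $\tau$ carry $0$ to $00$ and $11$ to $111$. In both cases $\tau$ carries $0$ to $00$. The pair $(\chi_0(\tau),\chi_1(\tau))$ equals $(1,-1)$ in the first case and $(1,1)$ in the second.

Fix a finite symmetric generating set $S_0$, with constant $K_0$ as in \S\ref{SecPrelim}, and put $\phi=\phi_{01}$. For a large integer $Q$, let $S$ consist of
\begin{itemize}
\item the \textit{small} letters $S_0$,
\item the \textit{rising} letters $\phi^j\tau$ for $0\le j<Q$, and
\item the \textit{falling} letters $\tau^{-1}\phi^{-j}$ for $0\le j<Q$.
\end{itemize}
The conjugates $\tau^{-d}\phi\tau^d$, $d\geq 1$, are supported on the distinct intervals $I_{0^{d+1}1}$. Hence the $Q^n$ words of $n$ rising letters have distinct values, and $\omega\ge\log Q$.

Let $W$ have length at most $n$ and $J$-slack at most $t$. Suppose it has $n_0$ small, $n_+$ rising and $n_-$ falling letters. If $J=\In$, only small letters change $\chi_0+\chi_1$. If $J=\Lf$, only small letters change $\chi_0-\chi_1$. In either case
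$$\beta_0(W)\le t+2K_0n_0,\qquad \chi_0(W)\ge-t-2K_0n_0 .$$
In particular $n_+-n_-\ge-t-3K_0n_0$.

A rising letter that starts at height $h_0=p$ is \textit{open} until the height first returns to a value at most $p$. It is \textit{good} if this return happens, and no small letter starts at height at most $p+K_0$ while it is open. Letters that are open simultaneously have distinct starting heights. So at most $\beta_0(W)$ rising letters stay open to the end, and each small letter spoils at most $K_0$ others. The number $q$ of good letters thus satisfies
$$q\ge n_+-\beta_0(W)-K_0n_0\ge\half(n_++n_-)-2t-5K_0n_0 .$$

Consider a good letter $\phi^j\tau$. Its factor $\tau$ carries $01$ to $001$. By induction, the subsequent letters carry this vertex to $0^{d+1}1$ whenever the height is $p+d$, for as long as the letter is open. The return is made by a falling letter $\tau^{-1}\phi^{-j'}$, whose factor $\tau^{-1}$ carries the vertex back to $01$. So the element between $\phi^j$ and $\phi^{-j'}$ is the identity on $I_{01}$ and commutes with $\phi$. This holds whatever the exponents of $\phi$ in the other letters are. Therefore $\overline W$ depends on $j$ and $j'$ only through $j-j'$. Distinct good letters are paired with distinct falling letters.

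There are at most $(\sharp S_0+3)^n$ choices of $W$ apart from the exponents. Each gives at most $2^nQ^{n_++n_--q}$ values. Moreover,
$$n_++n_--q\le\min\{n-n_0,\ \tfrac n2+2t+5K_0n_0\}\le\Big(1-\frac1{20K_0}\Big)n+2t .$$
Hence $\omega_J\le\log(2\,\sharp S_0+6)+(1-\frac1{20K_0})\log Q$. This is less than $\log Q$ when $Q$ is large.
\end{proof}

\section{Genericity of irreducible elements}\label{SecGeneric}

\subsection{Statements and corollaries}

Main Theorem \ref{ThmA} is contained in the following statement, which identifies the exponent.

\begin{thm}\label{precise}
At least one type is critical. Main Theorem \ref{ThmA} holds with
$$
k=\begin{cases}
0&\text{if $\Lf$ is critical and $\In$ is not,}\\
1&\text{if $\In$ is critical and $\Lf$ is not,}\\
2&\text{if both are critical.}
\end{cases}
$$
\end{thm}

In other words, $k+1$ is the number of critical types among $\In,\Lf,\Out$.

\begin{proof}[Proof of Main Theorem \ref{ThmB}]
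Proposition \ref{examples} and Theorem \ref{precise} give generating sets $S$ and $S'$ with $k=0$ and $k=1$. Both word metrics are weighted word metrics on $S\cup S'$: give each additional generator its length in the metric in question. Join the two systems of lengths by a segment.

If all lengths change by factors between $c^{-1}$ and $c$, then so do $\omega$ and each $\omega_J$. These numbers are therefore continuous along the segment. The conditions $\omega_\In<\omega$ and $\omega_\Lf<\omega$ define disjoint open subsets of it, each containing an endpoint. Some point lies in neither, and there $k=2$.
\end{proof}

\subsection{Proof of Theorem \ref{precise}}

We assume the following estimates, which are proved in the last three sections. Say that a set $J$ of depths \textit{decays} if for every $\lambda>0$ there is $c>0$ such that
$$\mu_J(n,t)\prec e^{\lambda t-cn}\quad\text{for all } n,t .$$

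\begin{prop}[Growth of types]\label{key}
\leavevmode
\begin{enumerate}
\item For every type $J$ and every $\lambda>0$ we have $\mu_J(n,t)\prec e^{\lambda t}$.
\item If a type $J$ is critical, then there is $T$ with $\mu_J(n,T)\succ1$ for all large $n$. Otherwise $J$ decays.
\item The sets $\Lf\cup\{\gamma\}$ and $\In\cup\{\alpha_i\}$ decay.
\item At least one type is critical, and $\sharp B(n)\prec n^ke^{\omega n}$ for $n\geq 1$, with $k$ as in Theorem \ref{precise}.
\end{enumerate}
\end{prop}

\noindent\textbf{Case 1: $k=0$.} The growth is purely exponential by (\ref{fekete}) and Proposition \ref{key}(4). We count the reducible elements $g\in B(n)$.

Choose a shortest word $W$ for $g$, and positions $p_i$ where $h_i$ is minimal. Inverting $g$ if necessary, which costs a factor $2$ in the count, assume $p_0\le p_1$. Cut $W=UMV$ at these positions. Let $\varepsilon>0$ be small.

Suppose first that $\alpha_0(W)>\varepsilon n$. Then $n_1=\lceil\|U\|\rceil$ exceeds $\varepsilon n/K$. We have $\beta_0(U)=0$. Put $\ell=\beta_1(U)$. Since $h_1$ is minimal at $p_1\geq p_0$, we have $\ell\le\alpha_1(MV)$, and so $\ov(U,MV)\ge\ell$. For fixed $n_1$ and $\ell$, apply Lemma \ref{cost} with
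$$Y_1=N_\In(n_1+\sigma(\ell),\ell+3L),\qquad Y_2=B(n-n_1+1+\sigma(\ell)).$$
The type $\In$ decays. Taking $\lambda=\theta/2$, we find that the number of such $g$ is
$$\prec e^{\omega n}e^{-\theta\ell}\mu_\In(n_1+\sigma(\ell),\ell+3L)\prec e^{\omega n}e^{-\theta\ell/2-cn_1}.$$
The sum over $\ell\geq 0$ and $n_1>\varepsilon n/K$ is exponentially smaller than $e^{\omega n}$. The elements with $\beta_1(W)>\varepsilon n$ are treated in the same way, using the cut between $UM$ and $V$ and the type $\Out$.

It remains to treat the case $\alpha_0(W),\beta_1(W)\le\varepsilon n$. Let $y\in(0,1)$ be fixed by $g$, and suppose $y\le\half$. If $\delta_0(y)\le\alpha_0(W)+K$, then $\gamma(g)\le\alpha_0(W)+K+1$ by definition. If not, then $g$ is linear on $[0,y]$ by Lemma \ref{depth}(1). This forces $\beta_0(W)=\alpha_0(W)$, and Lemma \ref{depth}(2) gives the same bound. Symmetrically, $y\ge\half$ gives $\gamma(g)\le\beta_1(W)+K+1$. Hence
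$$g\in N_{\Lf\cup\{\gamma\}}(n,\,3\varepsilon n+K+1).$$
For small $\varepsilon$, this set is exponentially smaller than $e^{\omega n}$ by Proposition \ref{key}(3). So the reducible elements form a growth-tight set.

\medskip
\noindent\textbf{Case 2: $k\ge1$.} Fix an integer $T$ that satisfies Proposition \ref{key}(2) for all critical types, and put $m=T+K+2$. Choose $f_1,f_2\in F$ such that $f_1^{-1}$ carries $00,1$ to $0^m,1^m$, and $f_2$ carries $0,11$ to $0^m,1^m$. Let $a,b,c$ be values of words with $\In$-, $\Lf$- and $\Out$-slack at most $T$, respectively. Define
$$\Phi(a,b,c)=a'b'c',\qquad a'=af_1,\quad b'=x^mbx^m,\quad c'=f_2c .$$

We claim that $\Phi$ is at most four-to-one. By Lemma \ref{depth}(1):
\begin{itemize}
\item $a'^{-1}$ carries $00$ and $1$, so $(\half)a'\in[\frac14,\half]$;
\item $b'$ carries $0$, and $b'^{-1}$ carries $1$;
\item $c'$ carries $0$ and $11$, so $(\half)c'^{-1}\in[\half,\frac34]$.
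\end{itemize}
The element $d=b'c'$ carries $0$ to some $0^p$. Then $g=a'd$ satisfies $(\half)g\in[2^{-p-1},2^{-p}]$. So $g$ leaves at most two possibilities for $p$, and each determines $a'$ and $d$ by Lemma \ref{recover}. Next, $b'^{-1}$ carries $1$ to some $1^q$, and $(\half)d^{-1}\in[1-2^{-q},1-2^{-q-1}]$. So $d$ leaves at most two possibilities for $q$, and each determines $b'$ and $c'$. This proves the claim.

By Proposition \ref{key}(1) and (2), there is an integer $w$ such that, for critical $J$ and large $j$, the shell
$$A_J(j)=N_J(jw,T)\setminus N_J((j-1)w,T)$$
has $\succ e^{\omega jw}$ elements. Consider the triples in $A_\In(j_1)\times A_\Lf(j_2)\times A_\Out(j_3)$ with $j_1+j_2+j_3=j$. When $k=1$, take $b=1$ and $j_2=0$ instead. Impose also $j_1\ge(1-\varepsilon)j$ for a small fixed $\varepsilon>0$. For large $j$ there are $\succ j^ke^{\omega jw}$ such triples, and $\Phi$ maps them into $B(jw+O(1))$. With Proposition \ref{key}(4), this gives $\sharp B(n)\asymp n^ke^{\omega n}$.

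By Proposition \ref{key}(3), there is $\kappa>0$ such that all but an exponentially small proportion of the elements $a\in A_\In(j_1)$ lie outside both sets $N_{\In\cup\{\alpha_i\}}(j_1w,\kappa j_1w)$. Such an element has $\chi_i(a)\le2T-\kappa j_1w$. Therefore
$$\chi_i(\Phi(a,b,c))\le-\kappa(1-\varepsilon)jw+K\varepsilon jw+O(1),$$
which is negative for both $i$ if $\varepsilon$ is small and $j$ is large. An element whose slopes at both endpoints exceed $1$ has a fixed point in $(0,1)$. So reducible elements occupy a definite proportion of every large ball, and hence of every ball.

Finally, $N_\In(n,T)$ has a subset $A$ of size $\succ e^{\omega n}/n^2$ on which $\chi_0$ and $\chi_1$ are constant. The elements $\Phi(a,1,c)$ with $a,c^{-1}\in A$ lie in $B(2n+O(1))$ and in one coset of $[F,F]$. Hence $\omega([F,F])=\omega$.

This proves Theorem \ref{precise}, subject to Proposition \ref{key}. \qed

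\section{Counting with a prescribed slope}\label{SecSlope}

The goal of this section is the following bound, which is uniform in the slope at an endpoint.

\begin{prop}\label{slope}
For every type $J$ and every $t$,
$$\sup_{i,\,r}\ \sum_{n}\mu_J(n,t;\chi_i=r)<\infty .$$
Moreover, $\sum_n\mu_{\Lf\cup\{\gamma\}}(n,t)<\infty$.
\end{prop}

By the symmetries in \S\ref{SecPrelim}, it suffices to treat $\Lf$ for both $i$, and $\Out$ for $i=0$. We may take $t$ to be a large integer. For $A\subset F$ write $[A]=\sum_{g\in A}e^{-\omega|g|}$, so that
\begin{equation}\label{series}
\sum_ne^{-\omega n}\,\sharp(A\cap B(n))\prec[A].
\end{equation}

\begin{lem}\label{free}
Let $A$ be a subset of a subsemigroup $\mathcal S\subset F$. Let $\nu$ be a function on $\mathcal S$ that is constant on $A$. Suppose that $ab$ and $\nu(a)$ determine $a$, for all $a,b\in\mathcal S$. Then $[A]\le1$.
\end{lem}

\begin{proof}
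The multiplication map $A^q\to F$ is injective for each $q$. For $s>\omega$ this gives $(\sum_{a\in A}e^{-s|a|})^q\le\sum_{g\in F}e^{-s|g|}<\infty$. Let $q\to\infty$, and then let $s\to\omega$.
\end{proof}

\subsection{Sideways words}

Let $\mathcal T$ be the semigroup of elements $g$ such that $g$ carries $0$ and $g^{-1}$ carries $1$. Call $q\ge1$ a \textit{mark} of $g$ if $(1-2^{-q})g=2^{-p}$ for some integer $p\geq 1$. Let $\nu(g)$ be the number of marks.

We have $\nu(g)\le\gamma(g)$. Indeed, for any $y$, each mark satisfies $q\le\delta_1(y)$ or $p\le\delta_0(yg)$, and distinct marks have distinct values of $p$.

\begin{lem}\label{Tbound}
If one of $\chi_0,\chi_1,\nu$ is constant on $A\subset\mathcal T$, then $[A]\le1$.
\end{lem}

\begin{proof}
Let $a,b\in\mathcal T$, and suppose that $ab$ is known. Then $\chi_0(a)$ determines $\chi_0(b)$ and hence the point $(\half)b$. The number $\chi_1(a)$ determines the point $(\half)a^{-1}=1-2^{-q}$.

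This $q$ is the largest mark of $a$. Since $b$ is linear on $[0,\half]$, the elements $a$ and $ab$ have the same marks up to $q$. So $q$ is the $\nu(a)$-th smallest mark of $ab$, and $\nu(a)$ also determines $(\half)a^{-1}$. Now apply Lemmas \ref{recover} and \ref{free}.
\end{proof}

If $g\in N_\Lf(n,t)$ and $m=t+K$, then $x^mgx^m\in\mathcal T$ by Lemma \ref{depth}(1). This multiplication shifts $\chi_i$ by a constant, and it changes $|g|$ and $\gamma(g)$ by bounded amounts. Lemma \ref{Tbound} and (\ref{series}) now prove both assertions of Proposition \ref{slope} that concern $\Lf$.

\subsection{Outward words with an affine piece}

Let $\mathcal E$ be the set of elements $g$ such that
\begin{itemize}
\item $g$ carries $00$ to $0^p$ for some $p\ge2$, and $g$ carries $1$;
\item $g^{-1}$ carries $01$ to a vertex whose last digit is $1$.
\end{itemize}
The first condition implies $I_{01}g^{-1}\subset I_{01}$, and it follows that $\mathcal E$ is a semigroup.

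\begin{lem}\label{Ebound}
If $\chi_0$ is constant on $A\subset\mathcal E$, then $[A]\le1$.
\end{lem}

\begin{proof}
Let $a,b\in\mathcal E$, and suppose that $g=ab$ and $\chi_0(a)$ are known. Then we know $b$ on $I_{00}$, and hence $a^{-1}=bg^{-1}$ on $I_{00}$. This gives the left endpoint of $I_{01}a^{-1}$. A vertex with last digit $1$ is determined by the left endpoint of its interval, so we know $a^{-1}$ on $I_{01}$. We then know $(\half)b=(\half)a^{-1}g$, which determines $b$ and $a^{-1}$ on $I_1$. Thus $a$ is determined, and Lemma \ref{free} applies.
\end{proof}

For $\rho\geq 2$, let $\mathcal G_\rho$ be the set of elements $g\in\bigcup_nN_\Out(n,t)$ such that $g^{-1}$ carries some interior vertex of level at most $\rho$.

\begin{lem}\label{Gbound}
For each $\rho$, we have $\sup_r\,[\{g\in\mathcal G_\rho:\chi_0(g)=r\}]<\infty$.
\end{lem}

\begin{proof}
Put $m=t+K+\rho+1$, and choose $f$ carrying $00,1$ to $0^m,1^m$. Choose $d$ such that $f^{-1}$ carries every vertex of level $d$. For each interior $v$ of level at most $\rho$, choose $f_v$ that carries $v1^{d+1}$ to $01$ and is the identity on $I_{0^{\rho+1}}$ and $I_{1^{\rho+1}}$.

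Suppose $g\in\mathcal G_\rho$ and $g^{-1}$ carries $v$. Then $g$ carries $i^m$ to a vertex $i^j$ with $j\geq\rho+1$. Also, $(fg)^{-1}$ carries $v1^d$. Hence $fgf_v\in\mathcal E$. There are finitely many $v$, so Lemma \ref{Ebound} gives the result.
\end{proof}

\subsection{Arbitrary outward words}

We show that most outward words give an element of some fixed $\mathcal G_\rho$ once a suffix of bounded length is removed.

For $\omega<s\le\omega+1$ put
$$H(s)=\sup_r\sum_ne^{-sn}\,\sharp N_\Out(n,t;\chi_0=r).$$
This is finite by (\ref{fekete}). It suffices to bound it independently of $s$.

Fix a word $Z$ with $\chi_0(Z)=\chi_1(Z)=1$, and assume $t\ge\alpha_0(Z)+\alpha_1(Z)$. If $W$ has $\Out$-slack at most $t+3L$, then $Z^{t+3L}W$ has $\Out$-slack at most $t$. So the supremum defined with $t+3L$ in place of $t$ is $\prec H(s)$, uniformly in $s$.

Choose $0<\varepsilon<1$ with $16^\varepsilon<e^\omega$. Let $m$ be a large integer, and put $\ell=\lfloor\varepsilon m\rfloor$ and $\sigma=\sigma(\ell)\le m$. The terms with $n<m$ contribute at most $m\,\sharp B(m)$.

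For $n\ge m$ and $g\in N_\Out(n,t;\chi_0=r)$, choose a word $UV$ that witnesses this membership, with $\|U\|\le n-m$ and $\|V\|\le m+K$. The prefix $U$ also has $\Out$-slack at most $t$. We bound the contribution to the sum in three cases.

\medskip
\noindent\textbf{Case 1: $\sharp D(\overline V)\le\ell$.} There are at most $16^\ell$ possible elements $\overline V$. The contribution is at most $16^\ell e^{-\omega m}H(s)$.

\medskip
\noindent\textbf{Case 2: $\ov(U,V)\ge\ell$.} There are $\prec m$ possible values $r'$ of $\chi_0(V)$. For each of them, Lemma \ref{cost} bounds the number of elements by
$$e^{1-\theta\ell-2\omega\sigma}\,\sharp N_\Out(n-m+\sigma,t+3L;\chi_0=r-r')\ \sharp B(m+K+\sigma).$$
By (\ref{fekete}), the contribution is
$$\prec m\,e^{-\theta\ell-2\omega\sigma}e^{-\omega(m-\sigma)}\,\sharp B(m+K+\sigma)\,H(s)=e^{-\theta\varepsilon m+o(m)}H(s).$$

\medskip
\noindent\textbf{Case 3: $\ov(U,V)<\ell<\sharp D(\overline V)$.} Let $u$ be a vertex of least level in $D(V)\setminus R(U)$. All its proper ancestors lie in $D(V)\cap R(U)$, so its level is less than $\ell$. The element $\overline U{}^{-1}$ carries $u$, and hence the interior vertex $u01$. Thus $\overline U\in\mathcal G_{\ell+2}$. By Lemma \ref{Gbound} and (\ref{series}), the contribution is bounded by a constant that depends on $m$ but not on $r$ or $s$.

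\medskip
Fix $m$ so large that Cases 1 and 2 together contribute at most $\half H(s)$. Then $H(s)\le\half H(s)+C$ with $C$ independent of $s$. Letting $s\to\omega$ completes the proof of Proposition \ref{slope}. \qed

\section{Decomposition into three phases}\label{SecDecomp}

We now cut an arbitrary word into three main pieces and some side pieces. Every side piece has a large overlap with a neighbour, so the side pieces contribute only a bounded factor to the count.

\subsection{Constants}

Let $C_0$ be an upper bound for the suprema in Proposition \ref{slope} with $t=3L$. Fix an integer $\Delta\geq 1$ such that
\begin{equation}\label{Delta}
C_0\,e^{\omega+1}\sum_{r\ge\Delta}e^{-\theta r/4}\le\half .
\end{equation}

\subsection{The decomposition}

Given a word $W$, choose positions $p_i$ where $h_i$ is minimal, and cut $W=UMV$ at these two positions. We describe the case $p_0\le p_1$. Then $M$ has $\Lf$-slack zero, and $\beta_0(U)=\alpha_1(V)=0$. In the other case the indices are interchanged, and $M$ has $\Rt$-slack zero.

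Starting from $U$, repeat the following step. Suppose that the current prefix $U'$ satisfies $\beta_{1-i}(U')=0$, and put $r=\beta_i(U')$. If $r<\Delta$, stop and put $A=U'$. Otherwise write $U'=U''P$, cutting at a position where $h_i$ attains its minimum on $U'$. Then
$$\beta_i(U'')=0,\qquad \alpha_i(P)=\beta_{1-i}(P)=0,\qquad \chi_i(P)=\beta_i(P)=r .$$
Call $P$ a \textit{side piece of size $r$}, and continue with $U''$, interchanging $i$ and $1-i$. Side pieces are non-empty, so the process stops. The word $A$ has $\In$-slack less than $\Delta$.

Let $P'$ be the piece immediately to the right of $P$. It is either $M$ or the side piece removed in the previous step. In both cases, the value of $h_i$ at the end of $P'$ is at most its value at any earlier position. So $\alpha_i(P')\ge r$, and Lemma \ref{depth}(3) gives $\ov(P,P')\ge r$.

Applying the same procedure to $V^{-1}$, we obtain
$$W=A\cdot P_a\cdots P_1\cdot M\cdot Q_1\cdots Q_b\cdot Z .$$
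Here $Z$ has $\Out$-slack less than $\Delta$. Every side piece $P_l$ or $Q_l$ has $\Lf$- or $\Rt$-slack zero. If its size is $r$, then it has $\chi_i=\pm r$ for some $i$, and its overlap with its neighbour on the side of $M$ is at least $r$.

The \textit{pattern} $\pi$ of $W$ consists of the type of $M$ and the two lists of sizes. It determines the type, the index $i$ and the sign for each side piece. Let $q(\pi)=a+b$ be the number of side pieces, and let $|\pi|$ be the sum of their sizes. By (\ref{Delta}),
\begin{equation}\label{patterns}
\sum_\pi(C_0e^{\omega+1})^{q(\pi)}e^{-\theta|\pi|/4}\le 8 .
\end{equation}

\begin{lem}\label{short}
Let $J$ be a type, and suppose that $W$ has $J$-slack at most $t$. If one of the main pieces $A,M,Z$ has a type different from $J$, then it satisfies $|\chi_i|\le t+\Delta+|\pi|$ for an index $i$ determined by the two types.
\end{lem}

\begin{proof}
If $J\ne\In$, then $J$ contains some $\alpha_i$, and $-t\le\chi_i(A)\le\Delta$. The piece $Z$ is treated symmetrically.

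Suppose that $M$ has type $\Lf\neq J$. Then $J$ contains $\alpha_1$ or $\beta_0$. Both $\beta_1(U)$ and $\alpha_0(V)$ are at most $\Delta+|\pi|$, since each is either less than $\Delta$ or the size of a side piece. The claim follows from
\begin{align*}
0\le-\chi_1(M)&=\chi_1(U)+\alpha_1(W)\le\beta_1(U)+\alpha_1(W),\\
0\le\chi_0(M)&=\beta_0(W)-\chi_0(V)\le\beta_0(W)+\alpha_0(V).
\end{align*}
The type $\Rt$ is symmetric.
\end{proof}

\subsection{Counting decomposed words}

Below, $*$ denotes convolution of sequences on the non-negative integers. Put
$$\Psi=\mu_\In(\cdot,\Delta+3L)*\mu_\Lf(\cdot,\Delta+3L)*\mu_\Out(\cdot,\Delta+3L).$$

\begin{lem}\label{upper}
\leavevmode
\begin{enumerate}
\item For every type $J$ we have $\sum_{n\le N}\mu_J(n,t)\prec(t+1)^2N$ for all $N\geq 1$ and $t\geq 0$.
\item The sequence $\Psi$ is not summable.
\item If $\Psi(n)\prec(n+1)^k$ with $k\geq 0$, then $\sharp B(n)\prec(n+1)^ke^{\omega n}$.
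\end{enumerate}
\end{lem}

\begin{proof}
Let $J$ be a type or the empty set. For each $g\in N_J(n,t)$, choose a word that witnesses this membership, and decompose it. Fix the pattern $\pi$ and write $q=q(\pi)$. Round the lengths of the pieces up to integers, and increase one of these integers so that their sum is $n+q+3$. Fix these integers as well.

The $q$ cuts between a side piece and its neighbour on the side of $M$ are consecutive. Take either the odd-numbered or the even-numbered ones, whichever have total size at least $|\pi|/2$. Apply Lemma \ref{cost} to these cuts, with $\ell_c$ equal to the corresponding size.

Exchanges preserve $\chi_0$ and $\chi_1$. So a modified side piece is counted by a sequence $u_l=\mu_{J_l}(\cdot,3L;\chi_i=\pm r)$, whose sum is at most $C_0$. The modified main pieces are counted by sequences $u_A,u_M,u_Z$. These are the three factors of $\Psi$, restricted as in Lemma \ref{short} when $J$ is a type. Summing over the integer lengths and over patterns gives
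\begin{equation}\label{conv}
\mu_J(n,t)\prec\sum_\pi e^{(\omega+1)q-\theta|\pi|/2}\,\big(u_A*u_M*u_Z*u_1*\dots*u_q\big)(n+d_\pi),
\end{equation}
where $d_\pi=q+3+2\sum_c\sigma(\ell_c)\le3|\pi|+3$. By (\ref{patterns}), the sum over $\pi$ of $(C_0e^{\omega+1})^qe^{-\theta|\pi|/2}$ times any fixed polynomial in $|\pi|$ is finite.

(1) At least two main pieces have a type different from $J$. By Lemma \ref{short} and Proposition \ref{slope}, each of their sequences has sum $\prec t+1+|\pi|$. Since $|\chi_0|\le Kn$ on $B(n)$, the same proposition shows that the sum of the third sequence up to $N+d_\pi$ is $\prec N+d_\pi$. Now sum (\ref{conv}) over $n\le N$.

(2) and (3). Take $J=\emptyset$, so that $u_A*u_M*u_Z=\Psi$. Then (3) follows directly from (\ref{conv}). If $\Psi$ were summable, then $e^{-\omega n}\sharp B(n)$ would be summable too, contrary to (\ref{fekete}).
\end{proof}

\section{Submultiplicativity}\label{SecSub}

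The bounds on types obtained so far are averages over the radius. To make them pointwise we need submultiplicativity. Cutting a word may increase its slack, but only in proportion to the overlap, and Lemma \ref{cost} pays for that.

For a set $J$ of at most three depths and $0<\lambda\le\theta/9$, define
$$y_J(n)=\sum_{n',t\in\mathbb Z_{\ge0}}\mu_J(n',t)\,e^{-\lambda(t+|n'-n|)} .$$
This is finite by (\ref{fekete}). Moreover $y_J(n+1)\asymp y_J(n)$, and $\mu_J(n,t)\prec e^{\lambda t}y_J(n)$.

\begin{lem}\label{sub}
We have $y_J(n+m)\prec y_J(n)\,y_J(m)$. Consequently, $y_J$ is either bounded away from zero or tends to zero exponentially fast.
\end{lem}

\begin{proof}
Fix $n$ and $m$. For each $n'$, choose integers $n_1,n_2\geq 0$ with
$$n_1+n_2=n',\qquad |n_1-n|+|n_2-m|=|n'-n-m| .$$
For each element of $N_J(n',t)$, choose a word $UV$ that witnesses this membership, with $\|U\|\le n_1$ and $\|V\|\le n_2+K$. Sort the elements by $\ell=\ov(U,V)$ and by the $J$-slack of $U$, rounded up to an integer $t_1$. By Lemma \ref{depth}(4), the $J$-slack of $V$ is at most $t_2=t-t_1+6\ell+3K+7$. Lemma \ref{cost} gives
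$$\mu_J(n',t)\prec\sum_{\ell,\,t_1}e^{-\theta\ell}\,\mu_J\big(n_1+\sigma(\ell),t_1+3L\big)\,\mu_J\big(n_2+K+\sigma(\ell),t_2+3L\big),$$
where the sum is restricted to $t_2\geq 0$.

For fixed $\ell$, the four arguments on the right determine $n'$, $t$ and $t_1$. They also satisfy
$$t_1+t_2+6L+|n_1+\sigma(\ell)-n|+|n_2+K+\sigma(\ell)-m|\le t+|n'-n-m|+8\ell+O(1).$$
Hence $y_J(n+m)\prec\sum_\ell e^{(8\lambda-\theta)\ell}y_J(n)y_J(m)$, and the series in $\ell$ converges.

So $Cy_J$ is submultiplicative for some constant $C$. Either $Cy_J(n)\ge1$ for all $n\geq 1$, or $y_J$ tends to zero exponentially fast.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
It suffices to consider $\lambda\le\theta/9$.

(1) Let $J$ be a type. Lemma \ref{upper}(1) gives $\sum_{n\le N}y_J(n)\prec N$. So there is a constant $C$, independent of $N$, such that $y_J(n)\le C$ for more than half of the integers $n\in[0,N]$. Some $n$ then has both $y_J(n)\le C$ and $y_J(N-n)\le C$. By Lemma \ref{sub}, $y_J(N)\prec1$.

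(2) If $y_J$ tends to zero exponentially fast, then $\mu_J(n,t)\prec e^{\lambda t-cn}$ for some $c>0$, and $J$ is not critical.

Suppose instead that $y_J$ is bounded away from zero. By (1) with $\lambda/2$, the terms of $y_J(n)$ with $t+|n'-n|>T$ have a sum that tends to zero as $T\to\infty$, uniformly in $n$. So for a suitable $T$ and each $n$, some pair $(n',t)$ with $t+|n'-n|\le T$ has $\mu_J(n',t)\succ1$. Since $N_J(n',t)\subset N_J(n+T,T)$, we get $\mu_J(n+T,T)\succ1$, and $J$ is critical.

Thus, for every $\lambda$, the second alternative holds exactly when $J$ is critical.

(3) Let $J$ be one of these sets. It contains a type, so $\mu_J(n,t)\prec e^{\lambda t/2}$ by (1). For fixed $t$, Proposition \ref{slope} shows that $\mu_J(n,t)\to0$ as $n\to\infty$. In the case $J=\In\cup\{\alpha_i\}$, this uses that $|\chi_i|\le t$ on $N_J(n,t)$. By dominated convergence, $y_J(n)\to0$. The convergence is exponentially fast by Lemma \ref{sub}, so $J$ decays.

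(4) By (1) and (2), each factor of $\Psi$ is bounded, and it is summable unless its type is critical. Lemma \ref{upper}(2) therefore shows that some type is critical. If $k+1$ of the three factors are critical, then $\Psi(n)\prec(n+1)^k$, and Lemma \ref{upper}(3) gives the bound on $\sharp B(n)$.
\end{proof}

\end{document}
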